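\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{maindefn}[maintheo]{{\sc Definition}}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\X}{{\mathbf X_\Gamma}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\xcal}{{\mathcal X}}
\newcommand{\bcal}{{\mathcal B}}
\newcommand{\ecal}{{\mathcal E}}
\newcommand{\hcal}{{\mathcal H}}
\newcommand{\lcal}{{\mathcal L}}
\newcommand{\ncal}{{\mathcal N}}
\newcommand{\ocal}{{\mathcal O}}
\newcommand{\pcal}{{\mathcal P}}
\newcommand{\qcal}{{\mathcal Q}}
\newcommand{\tcal}{{\mathcal T}}
\newcommand{\ucal}{{\mathcal U}}
\newcommand{\Tr}{\operatorname{Tr}}
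\newcommand{\hs}{\operatorname{HS}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum unique ergodicity in all aspects]
{Quantum unique ergodicity in the level aspect, and in all aspects at once, on compact arithmetic hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be the compact hyperbolic surface attached to a maximal order in an
indefinite quaternion division algebra over $\Q$. We prove that the mass of a
Maass or holomorphic newform of level $N$, pushed forward to $\X$, becomes
equidistributed as $N\to\infty$. The level may be any integer prime to the
discriminant. The estimate is unconditional, holds on the unit tangent bundle,
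and is uniform in the level, the weight and the eigenvalue. It also applies to
new eigenfunctions on principal congruence covers whose level is odd and has few
prime factors. The proof uses no invariant flow, measure classification or
Fourier expansion. Hecke relations at one set of primes turn a failure of
equidistribution into concentration on a very thin family of subspaces. Hecke
relations at a second set of primes exclude such concentration.
\end{abstract}

\maketitle

\section{Introduction}

The matrix elements $\la a f,f\ra$ of an eigenfunction $f$ on a compact
hyperbolic surface are usually studied through the geodesic flow. Their limits
are invariant when the eigenvalue tends to infinity, and Anantharaman and
Zelditch \cite{AZ} made this invariance exact by intertwining the Wigner
distributions with the Patterson-Sullivan distributions. The central problem is
quantum unique ergodicity \cite{RS}: the only limit should be Liouville measure.
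For Hecke eigenfunctions on arithmetic surfaces, Lindenstrauss \cite{L} solved
it by classifying positive invariant measures.

The same question arises in limits where no flow is available. One may keep the
eigenvalue bounded and let $f$ live on a congruence cover of growing degree, or
one may take holomorphic forms of growing weight. On the modular surface these
limits are treated by Fourier expansion at the cusp, a tool that a compact
surface does not have. In this article we give an argument that needs neither a
flow nor a cusp. Our main result, Theorem \ref{MAIN}, is equidistribution on a
compact arithmetic surface as soon as one of the level, the weight and the
eigenvalue is large.

\subsection{Notation}
Let $B$ be a quaternion division algebra over $\Q$, split over $\R$, of
discriminant $D$. Let $\ocal$ be a maximal order. We put $G=PSL(2,\R)$,
$\Gamma=\ocal^1/\{\pm1\}$ and $\X=\Gamma\backslash\mathbf H$, so that
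$S\X=\Gamma\backslash G$.

Let $\G$ be the algebraic group $B^\times/\Q^\times$, and let
$\xcal=\G(\Q)\backslash\G(\A)$, with its invariant probability measure. Let
$K_p$ be the image of $\ocal_p^\times$ in $\G(\Q_p)$, and $K=\prod_pK_p$. By
strong approximation $\xcal/K=\Gamma\backslash G$. For $p\nmid D$ we identify
$K_p$ with $PGL(2,\Z_p)$. For $N$ prime to $D$ we have the usual subgroups
$K(N)\subset K_0(N)\subset K$, and $\xcal/K_0(N)=\Gamma_0(N)\backslash G$. The
Casimir operator $\Omega$ of $G$ is normalized to act as the laplacian in
weight $0$.

Let $\pi\subset L^2(\xcal)$ be an irreducible, infinite-dimensional
representation of $\G(\A)$, with Casimir eigenvalue $\Lambda$. Let $f\in\pi$ be
fixed by $K(N)$, where $(N,D)=1$. We measure the size of $f$ by
$$t=1+|\Lambda|^{1/2},\qquad Z=Nt.$$

\begin{maindefn}\label{NEW}
We say that $f$ is new of level $N$ in either of the following cases.
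\begin{enumerate}
\item[(a)] $f$ is fixed by $K_0(N)$, and $N$ is the conductor of $\pi$ away
from $D$.
\item[(b)] $N$ is odd and has at most $(\log\log Z)^5$ prime factors, and for
each $p^c\,\|\,N$ the function $f$ is orthogonal to all functions invariant
under the principal congruence subgroup of level $p^{c-1}$ of $SL(2,\Z_p)$.
\end{enumerate}
\end{maindefn}

Case (a) contains all classical newforms on $\Gamma_0(N)$. Case (b) concerns
principal congruence covers, for instance those of prime level.

\subsection{Statement of results}

\begin{maintheo}\label{MAIN}
There is a constant $C$, depending only on $\ocal$, with the following
property. Let $f$ be new of level $N$, with $\norm f_2=1$ and $Z\ge100$. Assume
that $f$ is a combination of vectors whose $SO(2)$-weights are at most
$tZ^{1/4}$ in absolute value. Then for every $a\in C^2(S\X)$,
$$\left|\int_\xcal a\,|f|^2-\int_\xcal a\right|
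\le C\,\norm a_{C^2}\,(\log\log Z)^{-1/72}.$$
\end{maintheo}

A Maass form has weight $0$, and a holomorphic form of weight $k$ has
$k\le2t$. The weight condition therefore holds for both.

\begin{maincor}\label{LEVEL}
Let $f_j$ be $L^2$-normalized Maass or holomorphic newforms on
$\Gamma_0(N_j)$, with $(N_j,D)=1$. Suppose that the maximum of the level, the
weight and the Laplace eigenvalue tends to infinity. Then the pushforward of
the mass of $f_j$ to $\X$ converges weakly to normalized hyperbolic area.
\end{maincor}

Now let $f$ be a normalized Maass newform, and let $f_m$ be a unit vector of
weight $m$ in the $G$-module generated by $f$, with $f_0=f$. Up to
normalization, the numbers $\la af,f_m\ra$ are the terms in the $SO(2)$-Fourier
expansion of the Wigner distribution of $f$ \cite{Z,AZ}. Polarizing Theorem
\ref{MAIN} gives the following.

\begin{maincor}\label{WIGNER}
For $|m|\le Z^{1/4}$ and $a\in C^2(S\X)$,
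$$\la af,f_m\ra=\delta_{m,0}\int a
+O\big(\norm a_{C^2}(\log\log Z)^{-1/72}\big).$$
\end{maincor}

Thus the Wigner distributions, tested on $SO(2)$-finite symbols, tend to
Liouville measure in the level aspect even when the eigenvalue stays bounded.

\subsection{The method}
We arrange the values of $f$ near a point $x$ into a matrix $F(x)$. The rows are
indexed by Hecke neighbours of $x$ at a set $\pcal$ of small primes. The columns
are indexed by a small ball around $x$ and by the sheets of the cover. The Hecke
relations at $\pcal$ confine the columns to a fixed subspace.

Multiplication by a function $a$ of mean zero moves this subspace almost
completely off itself. Hence, if $\int a|f|^2$ is not small, $F(x)$ has
substantial mass in a very thin subspace $R(x)$ (Proposition \ref{THIN}).

A trace inequality then bounds this mass by the geometric mean of two Hecke
correlations, one of $(FF^*)^{1/2}$ and one of $(F^*F)^{1/2}$, averaged over a
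second set of primes. The first is at most logarithmic, by the Ramanujan bound
on average. The second has a power saving. To obtain it we combine a zero
density theorem with a positivity argument (Lemma \ref{AMPL}). That argument
sees $f$ only through one number, $Z$, which is why the result is uniform in all
aspects.

\subsection{Relations to other work}
The level aspect problem was posed for the modular surface by Kowalski, Michel
and VanderKam \cite{KMV}. For holomorphic forms on that surface, the weight
aspect is due to Holowinsky and Soundararajan \cite{HS}, and the level aspect to
Nelson \cite{N1} and Nelson, Pitale and Saha \cite{NPS}. Their method has
recently been extended to Maass forms by Huang \cite{Hu} and, as reported there,
independently by Thorner and by Zenz. All these proofs use the cusp.

On compact quotients, the eigenvalue aspect at fixed level is the theorem of
Lindenstrauss \cite{L}, which builds on \cite{BL}. Nelson \cite{N2} adapted that
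method to levels that are high powers of a fixed prime, where a $p$-adic flow
appears. In \cite{N3} he reduced the weight aspect on $\X$ to sums of Hecke
eigenvalues along irreducible quadratic polynomials, and explained why the
method of \cite{HS} does not bound them. The case $N=1$ of Corollary \ref{LEVEL}
includes the non-split case of the conjecture stated there. By Watson's formula
\cite{W}, results of this type would also follow from subconvexity for triple
product $L$-functions, which is not known in this generality.

Several of our tools are borrowed. The trace inequality is Baumgartner's
\cite{Ba}. Amplification goes back, in this setting, to Iwaniec and Sarnak
\cite{IS}, and the use of Hecke relations against concentration to
\cite{RS,BL}. The weighted norms of \S\ref{ITER} are those of Combes and Thomas
\cite{CT}. As in \cite{HS} and \cite{HR}, the saving comes from the divergence
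of $\sum1/p$.

Our method needs Hecke operators. It says nothing about non-arithmetic surfaces,
and its rate is far too weak for the variance conjecture of \cite{AZ}.

\vspace{.3cm}
{\bf Conventions.} We write $\ell=\log\log Z$ and assume, as we may, that $Z$ is
large. Implied constants depend at most on $\ocal$. We call a quantity
\emph{moderate} if it is at most $\exp(O(\ell^{-2}\log Z))$. For an operator $U$
we put $|U|=(U^*U)^{1/2}$. For functions on $\xcal$ with values in
Hilbert-Schmidt operators, $\la U,V\ra=\int\Tr(V^*U)$, and $\norm U$ is the
associated norm. The number of prime factors of $N$ is $\nu(N)$.

\section{Harmonic analysis on $\xcal$}

\subsection{Hecke operators}
For $p\nmid D$, the quotient $\G(\Q_p)/K_p$ is a tree of degree $p+1$ with root
$o$. If $u$ is $K_p$-invariant, $u(xv)$ is defined for every vertex $v$. We
write $A_p^{(j)}$ for the average over the sphere of radius $j$.

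The normalized Hecke operators $T_n$, $(n,D)=1$, are self-adjoint and satisfy
$T_mT_n=\sum_{e|(m,n)}T_{mn/e^2}$. Each $T_n$ is a sum of translations with
nonnegative coefficients, of total mass $n^{-1/2}\sum_{e|n}e$. Hence, for
functions with values in positive operators,
\begin{equation}\label{POS}
0\le\la U,T_nV\ra\le\la U',T_nV'\ra
\qquad\text{if }0\le U\le U',\ 0\le V\le V'.
\end{equation}
If $T_p$ acts by $\lambda(p)$, then $T_{p^2}$ acts by
$\lambda(p^2)=\lambda(p)^2-1$. The operators $A_p^{(1)}$ and $A_p^{(2)}$ act by
\begin{equation}\label{OMEGA}
\omega_p=\frac{\sqrt p\,\lambda(p)}{p+1}\qquad\text{and}\qquad
\omega_p'=\frac{(p+1)\omega_p^2-1}{p}\ge-\frac1p .
\end{equation}

\subsection{The automorphic spectrum}\label{SPEC}
The space $L^2(\xcal)$ is the sum of the quadratic characters $\eta\circ\nrd$ and
of infinite-dimensional representations $\sigma$. Let $\E$ be the projection
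onto the span of the characters. It is the conditional expectation with respect
to the map $\nrd:\xcal\to\A^\times/\Q^\times\A^{\times2}$, and it commutes with
the $T_n$. If $u$ is invariant under a subgroup of $K$ whose reduced norms fill
$\widehat\Z^\times$, then $\E u=\int u$.

We identify $\sigma$ with its Jacquet-Langlands transfer \cite{JL}. Every
$\sigma$ that we meet has a $K_p$-fixed vector for $p|D$, so its transfer is a
twist of the Steinberg representation at these primes. It is therefore not
dihedral. This has two consequences. First, $\ad\sigma$ is cuspidal on $GL(3)$
\cite{GJ}. Second, $\pi\otimes\eta\not\simeq\pi$ for $\eta\neq1$, so that
\begin{equation}\label{TWIST}
\E(f_1\overline{f_2})=\la f_1,f_2\ra\qquad(f_1,f_2\in\pi).
\end{equation}

By Kim and Sarnak \cite{KS}, the Satake parameters of $\sigma$ at an unramified
prime $p$ have modulus at most $p^{7/64}$. So on $\sigma$,
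\begin{equation}\label{GAP}
\norm{A_p^{(j)}}\le(j+1)\,p^{-25j/64}.
\end{equation}
If $\sigma$ has a $K(N')$-fixed vector and Casimir eigenvalue $\Lambda_\sigma$,
its analytic conductor satisfies $C(\sigma)\ll N'^2(1+|\Lambda_\sigma|)$, and
$C(\ad\sigma)\ll C(\sigma)^{O(1)}$.

\subsection{Averages over primes}
We use two results on cuspidal representations $\Pi$ of $GL(n)$ over $\Q$, for
$n\in\{2,3\}$ and trivial central character. The first follows from the
positivity of the coefficients of $-L'/L(s,\Pi\times\widetilde\Pi)$; see
\cite[Lemma 2.3]{ST}. For $0<\epsilon\le1$,
\begin{equation}\label{RS}
\sum_{q\text{ unramified}}\frac{|\lambda_\Pi(q)|^2\log q}{q^{1+\epsilon}}
\le\frac1\epsilon+O(\log 2C(\Pi)).
\end{equation}
The second is a weak form of the zero density theorem of Thorner and Zaman
\cite{TZ}. Let $N_\Pi(\alpha,H)$ count the zeros of $L(s,\Pi)$ with
$\Re s\ge\alpha$ and $|\Im s|\le H$. There is an absolute constant $A_0$ such
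that, for $C_0,H\ge2$ and $1/2\le\alpha\le1$,
\begin{equation}\label{DENSITY}
\sum_{C(\Pi)\le C_0}N_\Pi(\alpha,H)\ll_\epsilon(C_0H)^{A_0(1-\alpha)+\epsilon}.
\end{equation}

We fix a small absolute constant $\beta\in(0,1/10]$, to be specified in the next
proof, and put
$$A=100/\beta,\qquad Q=(\log Z)^A.$$
Let $\qcal$ be the set of primes $q\in[Q,2Q]$ that do not divide $ND$. Fix a
nonzero smooth function $\psi\ge0$ supported in $[1,2]$. Let $\alpha_q$,
$q\in\qcal$, be the probability weights proportional to $\psi(q/Q)\log q$. Since
$\nu(N)\ll\log Z$, we have $\alpha_q\ll Q^{-1}\log Q$. Define
$$\tcal=\sum_{q\in\qcal}\alpha_q(T_q+T_{q^2}).$$
Its total mass is $O(Q)$. If $\sigma$ is unramified on $\qcal$, then $\tcal$
acts on it by
$$\theta(\sigma)=\sum_q\alpha_q\big(\lambda_\sigma(q)+\lambda_\sigma(q)^2-1\big).$$

\begin{lem}\label{PRIMES}
\begin{enumerate}
\item If $\sigma$ is unramified on $\qcal$ and $\log C(\sigma)\ll\log Z$, then
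$\sum_q\alpha_q\lambda_\sigma(q)^4\ll\log Z$. In particular
$|\theta(\sigma)|\ll\log Z$.
\item Among the $\sigma$ with a $K(N)$-fixed vector and $C(\sigma)\ll Z^3$, at
most $Z^{1/30}$ satisfy $\theta(\sigma)>Q^{-\beta}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply \eqref{RS} to $\ad\sigma$, with $\epsilon=1/\log Q$.

(2) Let $\Pi$ be $\sigma$ or $\ad\sigma$. Suppose that $L(s,\Pi)$ has no zero
with $\Re s\ge1-2\beta$ and $|\Im s|\le Q$. We apply the explicit formula
\cite[Ch.~5]{IK} with the test function $\psi(\cdot/Q)$. There are
$O(\log(Z(2+|y|)))$ zeros within distance $1$ of height $y$, and the Mellin
transform of $\psi$ decays rapidly. So the zeros contribute
$O(Q^{1-2\beta}\log Z)$. Higher prime powers and the primes dividing $ND$
contribute $O(Q^{3/4})$. Hence
$$\sum_q\alpha_q\lambda_\Pi(q)\ll Q^{-2\beta}\log Z.$$
If both $L$-functions are free of such zeros, then
$|\theta(\sigma)|\le Q^{-\beta}$.

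By \eqref{DENSITY}, the number of $\Pi$ with such a zero is at most $Z^{1/40}$,
provided $\beta$ is small enough. This fixes $\beta$. Finally, $\ad\sigma$
determines $\sigma$ up to a quadratic twist \cite{R}. The twist is unramified
outside $ND$, so there are only $Z^{o(1)}$ possibilities.
\end{proof}

\subsection{Local Schur orthogonality}
Let $\ucal$ be a fixed compact neighbourhood of the identity in $G$.

\begin{lem}\label{SCHUR}
Let $K'$ be a closed subgroup of $K$, with its Haar probability measure. Suppose
that every irreducible constituent of the $K'$-span of the unit vector
$f\in\pi$ has dimension at least $d$. Then
$$\int_\ucal\int_{K'}|\la\pi(g\kappa)f,f\ra|^2\,d\kappa\,dg\ll\frac1{td}.$$
\end{lem}

\begin{proof}
The $G\times K'$-span of $f$ is an orthogonal sum of representations
$\pi'\otimes\tau$, where $\pi'$ is irreducible with Casimir eigenvalue $\Lambda$
and $\dim\tau\ge d$. By duality, it is enough to bound the operator norm of
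$(\pi'\otimes\tau)(u)$ by $O((td)^{-1/2})\norm u_2$ for
$u\in L^2(\ucal\times K')$. The Peter-Weyl theorem gives
$$\int_\ucal\norm{\tau(u(g,\cdot))}_{\hs}^2\,dg\le\norm u_2^2/d.$$
For bounded $t$ we conclude by Cauchy-Schwarz. For large $t$ we apply, to each
matrix entry of $\tau(u(g,\cdot))$, the estimate
$$\norm{\pi'(u_0)}_{\hs}^2\ll t^{-1}\norm{u_0}_2^2,\qquad u_0\in L^2(\ucal).$$

For the discrete series this estimate is Schur orthogonality, the formal degree
being comparable to $t$. Otherwise $\pi'=\pi_r$ is in the unitary principal
series, with $r\asymp t$. In the compact picture, a matrix entry $h(s)$ of
$\pi_s(u_0)$ is a bounded function of $s\in\R$ whose Fourier transform is
supported in a fixed interval. Therefore
$$|r\,h(r)|^2\ll\int\frac{|s\,h(s)|^2\,ds}{(1+|s-r|)^{10}}
\ll r\int|h(s)|^2\,s\tanh(\pi s)\,ds.$$
Sum over the entries and use the Plancherel formula for $G$.
\end{proof}

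\section{The matrix $F(x)$}

From now on $f$ is as in Theorem \ref{MAIN}, and $\lambda(n)$ denotes its Hecke
eigenvalues. We may assume that $a$ is real, $\int a=0$ and
$\norm a_{C^2}\le1$.

In \S\ref{CONSTR} we shall choose a finite set $\pcal$ of primes, disjoint from
$\qcal$ and from the divisors of $D$. We shall also choose a finite set
$\bcal\subset\prod_{p\in\pcal}\G(\Q_p)$ with a probability measure $m$. There
are two cases.

\smallskip
{\sc Case I:} $\nu(N)\le\ell^5$. The primes in $\pcal$ do not divide $N$ and are
at most $(\log Z)^{1/2}$. The set $\bcal$ represents the product of the balls of
radius one in the trees at these primes.

{\sc Case II:} $\nu(N)>\ell^5$, so that $f$ is of type (a). The primes in
$\pcal$ divide $N$, the $\pcal$-part of $N$ is moderate, and $\bcal=\{1\}$.
\smallskip

Let $N_0$ be the $\pcal$-part of $N$, and $N_1=N_0\prod_{p\in\pcal}p$. In both
cases $N_1$ and $|\bcal|$ are moderate. Put $K'=\prod_{p\notin\pcal}K_p$. Then
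\begin{equation}\label{DIM}
\text{every constituent of the $K'$-span of $f$ has dimension}\ \ge NZ^{-o(1)}.
\end{equation}
Indeed, for type (a), the $K_p$-span of a new vector of conductor $p^c$ is
irreducible, of dimension $p$ if $c=1$ and $p^c(1-p^{-2})$ if $c\ge2$ \cite{C}.
For type (b), an irreducible representation of $SL(2,\Z/p^c)$, $p$ odd, that
does not factor through level $p^{c-1}$ has dimension at least $p^c/3$. This is
due to Frobenius for $c=1$; see \cite{BG} for $c\ge2$.

Fix a smooth function $\chi\ge0$ on $G$, supported within distance $1/\ell$ of
the identity, with $\int\chi^2=1$, $\chi^2\ll\ell^3$ and
$|\nabla\chi^2|\ll\ell^4$. Put $\hcal=\ell^2(\bcal)$ and
$\ecal=L^2(G\times K')$. For $x\in\xcal$, let $F(x):\ecal\to\hcal$ be the
operator with kernel
$$F(x;v,(h,\kappa))=m(v)^{1/2}\,\chi(h)\,f(xvh\kappa).$$
We record its properties. We have $\norm F=1$, and $T_nF=\lambda(n)F$ for
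$n=q,q^2$ with $q\in\qcal$. The matrix $FF^*$ is invariant under $K(N_1)$. By
\eqref{TWIST}, $\E(FF^*)$ is a constant matrix $\rho$, with entries
\begin{equation}\label{RHO}
\rho_{vv'}=\big(m(v)m(v')\big)^{1/2}\la f(\cdot\,v),f(\cdot\,v')\ra .
\end{equation}
Finally,
\begin{equation}\label{THETA}
F^*F(x)=\sum_vm(v)\,\Theta(xv),
\end{equation}
where $\Theta(x)$ is the positive rank one operator on $\ecal$ with kernel
$\chi(h)\chi(h')\overline{f(xh\kappa)}f(xh'\kappa')$.

Let $R$ be a measurable function from $\xcal$ to the orthogonal projections of
$\hcal$. We call $R$ \emph{thin} if it is $K_q$-invariant for all $q\in\qcal$
and
$$\int_\xcal\Tr\big(R(x)\rho\big)\,dx\le e^{-\ell^2}.$$

\begin{prop}\label{THIN}
One can choose $(\pcal,\bcal,m)$ as above, and a thin $R$, so that
$$\left|\int a|f|^2\right|\le O(\ell^{-1/72})+\norm{RF}.$$
\end{prop}

\begin{prop}\label{NONCONC}
For every thin $R$ we have $\norm{RF}\ll1/\log Z$.
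\end{prop}

Theorem \ref{MAIN} follows from these two propositions. The first is proved in
\S\ref{CONSTR}, and the second in \S\S\ref{SQUARE}--\ref{END}.

\section{Construction of the thin projection}\label{CONSTR}

\subsection{Levels with many prime factors}
We begin with Case II. Among the prime powers $p^c\,\|\,N$ with $p>100$, take
the $\lceil\ell^3\rceil$ smallest, and let $\pcal$ be the corresponding primes.
Since $\nu(N)>\ell^5$, we have $\log N_0\ll\ell^{-2}\log Z$.

For $J\subset\pcal$, let $w_J$ be the product of the Atkin-Lehner involutions at
the primes of $J$. Then $f(\cdot\,w_J)=\pm f$. So the function
$$\tilde a(x)=2^{-|\pcal|}\sum_{J\subset\pcal}a(xw_J)$$
satisfies $\int\tilde a|f|^2=\int a|f|^2$. The involution at $p^c\,\|\,N$ moves
the root of the tree a distance $c$. By \eqref{GAP},
$$|\la a(\cdot\,w_J),a\ra|\le2^{-|J|},\qquad\text{hence}\qquad
\norm{\tilde a}_2^2\le(3/4)^{|\pcal|}.$$

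Here $\hcal=\mathbf C$ and $\rho=1$. Let $R$ be the indicator function of
$\{|\tilde a|\ge1/\ell\}$. It is thin, by Chebyshev's inequality. Since
$\tilde a$ is Lipschitz and $K'$-invariant,
$$\int a|f|^2=\int\tilde a\,FF^*+O(1/\ell),$$
and the right side has modulus at most $\norm{RF}^2+O(1/\ell)$. This proves
Proposition \ref{THIN} in Case II. The rest of this section treats Case I.

\subsection{Stars and Hecke relations}
Put
$$y=\ell^{30},\qquad b=\ell^{1/3},\qquad\lcal=\log b,\qquad M=\ell^3.$$
For $p\nmid ND$, let $\omega_p$ be as in \eqref{OMEGA} for the form $f$, and put
$\gamma_p=1/p+\omega_p^2$. By \eqref{GAP}, $\gamma_p\le5p^{-3/4}$.

In each of the intervals $(y,y^b]$ and $(y^{8b},y^{8b^2}]$, the sum of $1/p$
over the primes $p\nmid N$ is $\lcal+o(1)$, because $\nu(N)\le\ell^5$. So we can
choose sets $\pcal_1$ and $\pcal_2$ of such primes, in the first and second
interval respectively, with
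\begin{equation}\label{MASS}
\Big|\sum_{p\in\pcal_i}\gamma_p-\lcal\Big|\le1\qquad(i=1,2).
\end{equation}
Let $\pcal=\pcal_1\cup\pcal_2$. Note that $y^{8b^2}\le(\log Z)^{1/2}$. By
\eqref{MASS}, any product $\prod_{p\in\pcal}(1+O(\gamma_p))$ is at most
$\ell^{O(1)}$.

Let $L_p$ be the set of the $p+1$ neighbours of $o$, which we call leaves. Let
$\bcal_p=\{o\}\cup L_p$. Give $o$ the mass $1/2$ and each leaf the mass
$1/(2p+2)$. Let $(\bcal,m)$ be the product over $p\in\pcal$, so that
$\hcal=\bigotimes_p\ell^2(\bcal_p)$. In $\ell^2(\bcal_p)$ consider the unit
vectors
$$u_p=(p+1)^{-1/2}\one_{L_p},\qquad
w_p=\frac{u_p-\omega_p\delta_o}{(1+\omega_p^2)^{1/2}}.$$
The relation $A_p^{(1)}f=\omega_pf$ says that the range of $F(x)$ is orthogonal
to $w_p$ in the $p$-th factor. Thus the projections
$$P_i=\bigotimes_{p\in\pcal_i}(1-w_pw_p^*)\qquad(i=1,2)$$
satisfy $P_iF=F$.

Let $a(x)$ denote the diagonal operator on $\hcal$ with entries $a(xv)$, and put
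$$S(x)=P_1\,a(x)\,P_2.$$
Since $a$ is Lipschitz and $K$-invariant, we obtain
\begin{equation}\label{SIGNAL}
\la SF,F\ra=\la aF,F\ra=\int a|f|^2+O(1/\ell).
\end{equation}

Next we describe $\rho$. By \eqref{RHO}, $\rho=\bigotimes\rho_p$. The entry of
$\rho_p$ at a pair of vertices is the geometric mean of their masses, multiplied
by $1$, $\omega_p$ or $\omega_p'$ according as their distance is $0$, $1$ or
$2$. Put
$$\xi_o=\delta_o+\omega_pu_p,\qquad
\xi_l=\delta_l-(p+1)^{-1/2}u_p\quad(l\in L_p).$$
Then \eqref{OMEGA} gives
$$\rho_p=\frac12\,\xi_o\xi_o^*
+\frac{1-\omega_p'}{2p+2}\sum_{l\in L_p}\xi_l\xi_l^*.$$
For $v\in\bcal$ let $\xi_v=\bigotimes_p\xi_{v_p}$. As $1-\omega_p'\le1+1/p$, we
get
\begin{equation}\label{MIX}
\rho\le\ell^{O(1)}\sum_vm(v)\,\xi_v\xi_v^*.
\end{equation}

\subsection{An equidistribution estimate}

\begin{lem}\label{MATRIX}
Let $p\in\pcal_1$, $p'\in\pcal_2$ and $x\in\xcal$. The matrix
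$(a(xll'))_{l\in L_p,\,l'\in L_{p'}}$ has norm $O(p^{1/4}p'^{1/2})$.
\end{lem}

\begin{proof}
Let $l_1\ne l_2$ be in $L_p$, and put $g(x)=a(xl_1)a(xl_2)$. The inner product
of the two corresponding rows is $(p'+1)A_{p'}^{(1)}g(x)$.

The function $g$ is invariant under the stabilizer of $l_1$ and $l_2$ in $K$.
This subgroup has index $p(p+1)$, and its reduced norms fill
$\widehat\Z^\times$. So $\E g=\int g$, and \eqref{GAP} applies to $g-\int g$ and
to its derivatives along $G$. Sobolev's inequality on a cover of degree $p(p+1)$
of $S\X$ gives
$$\Big\|A_{p'}^{(1)}g-\int g\Big\|_\infty\ll p\,p'^{-1/4}\le p^{-1},$$
since $p'\ge p^8$. Also $\int g=\la A_p^{(2)}a,a\ra\ll p^{-1/2}$.

The Gram matrix of the rows, divided by $p'+1$, therefore has diagonal entries
at most $1$ and other entries $O(p^{-1/2})$. Its norm is $O(p^{1/2})$.
\end{proof}

\subsection{The operator $S(x)$ near a base point}
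Fix $v\in\bcal$. Put $s_p=1/p$ if $v_p$ is a leaf, and $s_p=\omega_p^2$ if
$v_p=o$. We call $v$ \emph{good} if
$$\sum_{p\in\pcal_i}s_p\ge\lcal/3\qquad(i=1,2).$$
Under $m$ the $s_p$ are independent, lie in $[0,\gamma_p]$, and have mean
$\gamma_p/2$. Hoeffding's inequality and \eqref{MASS} give
\begin{equation}\label{BAD}
m\{v\text{ not good}\}\le\exp(-\ell^{20}).
\end{equation}

For $v'\in\bcal$, let $d_v(v')$ be the number of primes $p$ with $v_p'\ne v_p$.
We regard $d_v$ as a diagonal operator on $\hcal$. Let $\one_M$ be the
projection onto $\{d_v\le M\}$.

\begin{lem}\label{LOCAL}
For every good $v$ and every $x$,
$$\norm{P_1\one_M\,a(x)P_2}\le\delta:=5\,\ell^{-1/72}.$$
\end{lem}

\begin{proof}
Let $n_p$ be the orthogonal projection of $\ell^2(\bcal_p)$ onto the indicator
function of $L_p\setminus\{v_p\}$. Put
$\Pi_i=\bigotimes_{p\in\pcal_i}(1-n_p)$.

For $J\subset\pcal$, let $\hcal_J$ be the span of those $\delta_{v'}$ for which
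$v'$ differs from $v$ exactly at the primes of $J$. The operators $a(x)$ and
$n_p$ preserve each $\hcal_J$, so they commute with $\one_M$. Moreover $n_p=0$
on $\hcal_J$ if $p\notin J$.

We first claim that
\begin{equation}\label{HOLES}
\norm{P_i\Pi_i\one_M}\le2\,\ell^{-1/72}.
\end{equation}
Put $z_p=(1-n_p)w_p$. Then $z_p=c_p\delta_{v_p}+z_p'$, where
$z_p'\perp\delta_{v_p}$, $c_p^2\ge s_p/2$ and $\norm{z_p'}^2\le\gamma_p$. The
inequality $|\alpha+\alpha'|^2\ge|\alpha|^2/2-|\alpha'|^2$ gives
$$0\le(1-n_p)(1-w_pw_p^*)(1-n_p)\le1-z_pz_p^*\le D_p,$$
where $D_p$ is diagonal, equal to $1-s_p/4$ at $v_p$ and to $1+\gamma_p$
elsewhere. Taking tensor products, we get
$\Pi_iP_i\Pi_i\le\bigotimes_{p\in\pcal_i}D_p$. On the range of $\one_M$, the
right side is at most
$$\exp\Big(-\frac14\sum_{p\in\pcal_i}s_p+2M\max_{p\in\pcal}\gamma_p\Big)
\le2e^{-\lcal/12}=2\,\ell^{-1/36}.$$
This proves \eqref{HOLES}.

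Next let $p\in\pcal_1$ and $p'\in\pcal_2$, and fix the coordinates at all other
primes. The norm of $n_pa(x)n_{p'}$ is then at most $(pp')^{-1/2}$ times the
norm of a submatrix of a matrix as in Lemma \ref{MATRIX}. Hence
$\norm{n_pa(x)n_{p'}}\ll y^{-1/4}$.

We have the telescoping identity
$$1-\Pi_i=\sum_{p\in\pcal_i}n_p\prod_{p''\in\pcal_i,\ p''<p}(1-n_{p''}).$$
On $\hcal_J$ with $|J|\le M$, at most $M$ of its terms are nonzero. It follows
that
$$\norm{(1-\Pi_1)\one_M\,a(x)(1-\Pi_2)}\ll M^2y^{-1/4}=\ell^{-3/2}.$$
To conclude, write
$$a=\Pi_1a+(1-\Pi_1)a\,\Pi_2+(1-\Pi_1)a(1-\Pi_2).$$
The contributions of the first two terms are bounded by \eqref{HOLES} and its
adjoint.
\end{proof}

\subsection{Iteration}\label{ITER}
Let $R(x)$ be the spectral projection of $S(x)^*S(x)$ for the interval
$[4\delta^2,\infty)$. It is $K_q$-invariant for $q\in\qcal$. By \eqref{SIGNAL},
$$\left|\int a|f|^2\right|\le\norm{SF}+O(1/\ell)
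\le2\delta+\norm{RF}+O(1/\ell).$$
It remains to show that $R$ is thin.

Fix a good $v$, and introduce the weighted norm
$\norm\xi_v=\norm{e^{d_v}\xi}$. Since $|w_p(v_p)|^2\le\gamma_p$, the idempotent
$w_pw_p^*$ has norm $1+O(\gamma_p)$ for the $p$-th factor of the weighted norm.
A nontrivial idempotent on a Hilbert space has the same norm as its complement.
Hence $P_1$ and $P_2$ have weighted norm at most $\ell^{O(1)}$, and so do $S(x)$
and $S(x)^*$. Similarly $\norm{\xi_v}_v\le\ell^{O(1)}$.

We have $\norm{(1-\one_M)\xi}\le e^{-M}\norm\xi_v$. Lemma \ref{LOCAL} therefore
gives
$$\norm{S\xi},\ \norm{S^*\xi}\ \le\
\delta\norm\xi+e^{-M}\ell^{O(1)}\norm\xi_v.$$
Apply this $2j$ times, with $j=\lceil\ell^2\rceil$. We find
$$\norm{R(x)\xi_v}\le(2\delta)^{-2j}\norm{(S^*S)^j\xi_v}
\le4^{-j}\ell^{O(1)}+e^{-\ell^3}\ell^{O(j)}\le e^{-\ell^2}.$$
Together with \eqref{MIX} and \eqref{BAD}, this shows that
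$\Tr(R(x)\rho)\le e^{-\ell^2}$ for every $x$. Proposition \ref{THIN} is proved.
\qed

\section{The Hecke spectrum of $f\otimes\overline f$}\label{SQUARE}

The aim of this section is the following estimate, valid in both cases.

\begin{prop}\label{SAVING}
We have $\big\|\tcal|F|\big\|\ll Q^{-\beta}$.
\end{prop}

\subsection{Spectral decomposition of $\Theta$}
The function $\Theta$ of \eqref{THETA} is $K(N)$-invariant. We write
$$\Theta=\E\Theta+\sum_\sigma\Theta_\sigma,$$
where $\sigma$ runs over the infinite-dimensional representations with a
$K(N)$-fixed vector.

\begin{lem}\label{SIZE}
The norm $\norm\Theta$ is moderate, and $\norm{\E\Theta}^2\le Z^{-1+o(1)}$. The
representations with $|\Lambda_\sigma|>t^2Z$ contribute $O(Z^{-10})$ to
$\norm\Theta^2$. All the others have $C(\sigma)\ll Z^3$.
\end{lem}

\begin{proof}
Let $u$ be $K(N)$-invariant. Then $\int_{K'}|u(x\kappa)|^2d\kappa$ is a function
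on a cover of $S\X$ of degree at most $N_0^3$. Hence
\begin{equation}\label{SUP}
\sup_x\int_G\int_{K'}\chi(h)^2|u(xh\kappa)|^2\,d\kappa\,dh
\ll\ell^3N_0^3\norm u_2^2.
\end{equation}
Taking $u=f$ shows that $\norm\Theta$ is moderate.

By the hypothesis on the weights, the derivatives of $f$ of order $j$ along $G$
have $L^2$-norm $O_j((tZ^{1/4})^j)$. Leibniz's rule and \eqref{SUP} give
$$\norm{\Omega^j\Theta}\ll_jZ^{o(1)}(t^2Z^{1/2})^j.$$
For $j=11$ this is the bound on the tail. For the other $\sigma$ we have
$C(\sigma)\ll N^2t^2Z=Z^3$.

Finally, by \eqref{TWIST}, $\E\Theta$ is the constant operator with kernel
$\chi(h)\chi(h')\la\pi(h'\kappa')f,\pi(h\kappa)f\ra$. By Lemma \ref{SCHUR} and
\eqref{DIM}, the square of its Hilbert-Schmidt norm is
$O(\ell^3Z^{o(1)}/(tN))$.
\end{proof}

\subsection{No representation with a positive bias carries much mass}

\begin{lem}\label{AMPL}
If $C(\sigma)\ll Z^3$ and $\theta(\sigma)>0$, then
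$\norm{\Theta_\sigma}^2\le Z^{-1/10}$.
\end{lem}

\begin{proof}
We first bound the numbers $\mu(n)=\la\Theta,T_n\Theta\ra$ on average. They are
defined for $(n,ND)=1$, and are nonnegative by \eqref{POS}.

Let $\psi_0\in C_c^\infty(0,\infty)$ be nonnegative and at least $1$ on $[1,2]$.
Let $1\le Y\le Z^2$. Suppose $\sigma'$ has a $K(N)$-fixed vector and
$C(\sigma')\ll Z^3$. Mellin inversion and the convexity bound
\cite[Ch.~5]{IK} give
$$\sum_{(n,ND)=1}\psi_0(n/Y)\lambda_{\sigma'}(n)\ll Y^{1/2}Z^{3/4+o(1)},$$
since the missing Euler factors cost only $Z^{o(1)}$. On $\E\Theta$ and on the
tail we use the trivial bound $\norm{T_n}\le n^{1/2}Z^{o(1)}$. Lemma \ref{SIZE}
then gives
$$\sum_{(n,ND)=1}\psi_0(n/Y)\mu(n)
\le Z^{o(1)}\big(Y^{3/2}Z^{-1}+Y^{1/2}Z^{3/4}\big).$$
Put $X=Z^{7/8}$. Summing dyadically, we obtain
\begin{equation}\label{AVERAGE}
\sum_{n\le X^2,\ (n,ND)=1}\frac{\mu(n)}{\sqrt n}\le Z^{3/4+o(1)}.
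\end{equation}

Now we build an amplifier for $\sigma$. Since $\theta(\sigma)>0$ and
$\lambda\le(1+\lambda^2)/2$, we have $\sum_q\alpha_q\lambda_\sigma(q)^2>1/3$.
The primes with $|\lambda_\sigma(q)|<1/2$ contribute at most $1/4$ to this sum.
By Cauchy-Schwarz and Lemma \ref{PRIMES}(1), the remaining primes have
$\alpha$-measure $\gg1/\log Z$. Their number $J$ therefore satisfies
$J\gg Q/(\log Z\log Q)$.

Let $\ncal$ be the set of products of $s=\lfloor\log X/\log2Q\rfloor$ distinct
such primes. Then $\ncal\subset[1,X]$. As $s\le\log Z=Q^{1/A}$,
$$\sum_{n\in\ncal}|\lambda_\sigma(n)|\ge(J/2s)^s\ge X^{1-4/A}.$$
Apply the operator $\sum_{n\in\ncal}\operatorname{sgn}(\lambda_\sigma(n))\,T_n$
to $\Theta$ and take the square of the norm. By the Hecke relations and
$\mu\ge0$,
$$X^{2-8/A}\norm{\Theta_\sigma}^2
\le\sum_{n,n'\in\ncal}\ \sum_{e|(n,n')}\mu(nn'/e^2).$$
A given value $k=nn'/e^2$ arises at most $Z^{o(1)}X/\sqrt k$ times. Indeed
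$n/e$ divides $k$, and $e\le X/\sqrt k$. So \eqref{AVERAGE} bounds the right side
by $XZ^{3/4+o(1)}$. Since $A\ge1000$, we conclude that
$$\norm{\Theta_\sigma}^2\le Z^{-1/8+7/A+o(1)}\le Z^{-1/10}.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{SAVING}}
Let $\varpi$ be the spectral measure of $\Theta$ for the self-adjoint operator
$\tcal$. It is supported in an interval $[-C_1Q,C_1Q]$. Lemmas \ref{PRIMES}(2),
\ref{SIZE} and \ref{AMPL} give
$$\varpi\big((Q^{-\beta},\infty)\big)\le Z^{-1/20}.$$

Put $r=\lceil\ell^{-3/2}\log Z\rceil$. Then $(C_1Q)^r=Z^{o(1)}$, and the $r$-th
root of any moderate quantity is $O(1)$.

We control the negative spectrum by positivity. By \eqref{POS},
$\int s^{2r+1}d\varpi(s)\ge0$. Therefore
$$\int|s|^{2r+1}d\varpi\le2\int_{s>0}s^{2r+1}d\varpi
\le2\big(1+\norm\Theta^2\big)Q^{-\beta(2r+1)}.$$
Using $s^{2r}\le Q^{-2\beta r}+Q^\beta|s|^{2r+1}$, we deduce that
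\begin{equation}\label{POWER}
\norm{\tcal^r\Theta}\ll(1+\norm\Theta)\,Q^{-\beta r}.
\end{equation}

It remains to pass from $\Theta$ to $|F|$. Put $\epsilon=Q^{-2}|\bcal|^{-1/2}$.
Let $\Xi(x)$ be obtained from $|F(x)|$ by replacing its eigenvalues smaller than
$\epsilon$ by zero. Since $F(x)$ has rank at most $|\bcal|$,
$$\big\||F|-\Xi\big\|\le Q^{-2},\qquad\norm\Xi\le1,\qquad
0\le\Xi\le\epsilon^{-1}F^*F.$$
We use in turn H\"older's inequality for the spectral measure of $\Xi$, the
monotonicity \eqref{POS}, and \eqref{THETA}:
$$\norm{\tcal\Xi}\le\norm{\tcal^r\Xi}^{1/r}
\le\epsilon^{-1/r}\norm{\tcal^r(F^*F)}^{1/r}
\le\epsilon^{-1/r}\norm{\tcal^r\Theta}^{1/r}.$$
By \eqref{POWER} the last expression is $O(Q^{-\beta})$. Finally
$\big\|\tcal(|F|-\Xi)\big\|\ll Q^{-1}$. \qed

\section{Proof of Proposition \ref{NONCONC}}\label{END}

\subsection{A trace inequality}
For Hilbert-Schmidt operators $U,V:\ecal\to\hcal$ one has \cite{Ba}
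\begin{equation}\label{TRACE}
|\Tr(U^*V)|^2\le\Tr\big(|U|\,|V|\big)\,\Tr\big(|U^*|\,|V^*|\big).
\end{equation}
To see this, write $U=|U^*|^{1/2}u\,|U|^{1/2}$ and $V=|V^*|^{1/2}v\,|V|^{1/2}$,
where $u,v$ are the partial isometries of the polar decompositions. Then
$$\Tr(U^*V)=\Tr\Big(\big(|V|^{1/2}|U|^{1/2}\big)\,u^*
\big(|U^*|^{1/2}|V^*|^{1/2}\big)\,v\Big),$$
and \eqref{TRACE} follows by Cauchy-Schwarz.

Let $R$ be thin, and put $U=RF$. For $q\in\qcal$ and $n\in\{q,q^2\}$ we have
$\la U,T_nF\ra=\lambda(n)\norm U^2$. Apply \eqref{TRACE} to $U(x)$ and to each
translate of $F$ that occurs in $T_nF(x)$. Cauchy-Schwarz then gives
$$|\lambda(n)|\,\norm U^2\le
\big\la|U^*|,T_n|F^*|\big\ra^{1/2}\,\big\la|U|,T_n|F|\big\ra^{1/2}.$$
Since $\lambda(q^2)=\lambda(q)^2-1$, we have
$|\lambda(q)|+|\lambda(q^2)|\ge1/2$. Average with the weights $\alpha_q$ and
apply Cauchy-Schwarz once more:
\begin{equation}\label{KEY}
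\norm U^4\le4\,\big\la|U^*|,\tcal|F^*|\big\ra\ \big\la|U|,\tcal|F|\big\ra .
\end{equation}
As $\norm U\le1$, the last factor is $O(Q^{-\beta})$ by Proposition
\ref{SAVING}.

\subsection{The correlation on the side of the rows}

\begin{lem}\label{ROWS}
We have $\big\la|U^*|,\tcal|F^*|\big\ra\ll\log Z$.
\end{lem}

\begin{proof}
Put $\Phi=|F^*|$. It is a $K(N_1)$-invariant matrix-valued function of norm $1$.
We treat separately $\E\Phi$, the components of $\Phi$ with large Casimir
eigenvalue, and the rest.

For any $x,x'\in\xcal$, Jensen's inequality gives
$$\norm{R(x)\,(\E\Phi)(x')}_{\hs}^2
\le\Tr\big(R(x)\,\E(\Phi^2)(x')\big)=\Tr\big(R(x)\rho\big).$$
We have $|U^*|=|U^*|R$, and $\tcal$ has total mass $O(Q)$. Since $R$ is thin, it
follows that
$$\big|\big\la|U^*|,\tcal\E\Phi\big\ra\big|\ll Qe^{-\ell^2/2}\ll1.$$

Next we show that $\Phi$ varies slowly along $G$. Replacing $x$ by $xg$ in
$FF^*(x)$ amounts to replacing $\chi^2$ by $\chi^2(g^{-1}\cdot)$. We use the
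Powers-St{\o}rmer inequality \cite{PS}, which states that
$\norm{V_1^{1/2}-V_2^{1/2}}_{\hs}^2\le\Tr|V_1-V_2|$ for $V_1,V_2\ge0$. It gives
$$\norm{\Phi(\cdot\,g)-\Phi}^2\le\norm{\chi^2(g^{-1}\cdot)-\chi^2}_{L^1(G)}
\ll\ell\operatorname{dist}(g,1).$$
Smoothing $\Phi$ along $G$ at scale $Q^{-6}$ thus produces a function $\Phi'$
with $\norm{\Phi-\Phi'}\ll Q^{-2}$ and $\norm{\Omega\Phi'}\ll Q^{12}$. So the
part of $\Phi$ with $|\Lambda_\sigma|>Q^{14}$ has norm $O(Q^{-2})$, and it
contributes $O(Q^{-1})$.

The remaining $\sigma$ have a $K(N_1)$-fixed vector and
$|\Lambda_\sigma|\le Q^{14}$. They are unramified on $\qcal$ and satisfy
$\log C(\sigma)\ll\log Z$. By Lemma \ref{PRIMES}(1), $\tcal$ has norm
$O(\log Z)$ on their span.
\end{proof}

\subsection{Conclusion}
By \eqref{KEY}, Proposition \ref{SAVING} and Lemma \ref{ROWS},
$$\norm{RF}^4\ll Q^{-\beta}\log Z=(\log Z)^{-99}.$$
This proves Proposition \ref{NONCONC}, and with it Theorem \ref{MAIN}. \qed

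\begin{thebibliography}{KMV}

\bibitem[AZ]{AZ} N. Anantharaman and S. Zelditch, Intertwining the geodesic flow
and the Schr\"odinger group on hyperbolic surfaces, Math. Ann. 353 (2012).

\bibitem[Ba]{Ba} B. Baumgartner, An inequality for the trace of matrix products,
using absolute values, arXiv:1106.6189.

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, Expansion and random walks in
$SL_d(\Z/p^n\Z)$: I, J. Eur. Math. Soc. 10 (2008).

\bibitem[BL]{BL} J. Bourgain and E. Lindenstrauss, Entropy of quantum limits,
Comm. Math. Phys. 233 (2003).

\bibitem[C]{C} W. Casselman, The restriction of a representation of $GL_2(k)$ to
$GL_2(\mathfrak o)$, Math. Ann. 206 (1973).

\bibitem[CT]{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of
eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34
(1973).

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, A relation between automorphic
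representations of $GL(2)$ and $GL(3)$, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[HR]{HR} H. Helfgott and M. Radziwi\l\l, Expansion, divisibility and
parity, preprint (2021).

\bibitem[HS]{HS} R. Holowinsky and K. Soundararajan, Mass equidistribution for
Hecke eigenforms, Ann. of Math. 172 (2010).

\bibitem[Hu]{Hu} B. Huang, Effective quantum unique ergodicity on the modular
surface, arXiv:2612.22318.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, Analytic number theory, Amer. Math.
Soc., 2004.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, $L^\infty$ norms of eigenfunctions of
arithmetic surfaces, Ann. of Math. 141 (1995).

\bibitem[JL]{JL} H. Jacquet and R. Langlands, Automorphic forms on $GL(2)$,
Lecture Notes in Math. 114, Springer, 1970.

\bibitem[KS]{KS} H. Kim, Functoriality for the exterior square of $GL_4$ and the
symmetric fourth of $GL_2$, Appendix 2 by H. Kim and P. Sarnak, J. Amer. Math.
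Soc. 16 (2003).

\bibitem[KMV]{KMV} E. Kowalski, P. Michel and J. VanderKam, Rankin-Selberg
$L$-functions in the level aspect, Duke Math. J. 114 (2002).

\bibitem[L]{L} E. Lindenstrauss, Invariant measures and arithmetic quantum
unique ergodicity, Ann. of Math. 163 (2006).

\bibitem[N1]{N1} P. Nelson, Equidistribution of cusp forms in the level aspect,
Duke Math. J. 160 (2011).

\bibitem[N2]{N2} P. Nelson, Microlocal lifts and quantum unique ergodicity on
$GL_2(\Q_p)$, Algebra Number Theory 12 (2018).

\bibitem[N3]{N3} P. Nelson, Quadratic Hecke sums and mass equidistribution,
arXiv:2001.08704.

\bibitem[NPS]{NPS} P. Nelson, A. Pitale and A. Saha, Bounds for Rankin-Selberg
integrals and quantum unique ergodicity for powerful levels, J. Amer. Math. Soc.
27 (2014).

\bibitem[PS]{PS} R. Powers and E. St{\o}rmer, Free states of the canonical
anticommutation relations, Comm. Math. Phys. 16 (1970).

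\bibitem[R]{R} D. Ramakrishnan, Modularity of the Rankin-Selberg $L$-series, and
multiplicity one for $SL(2)$, Ann. of Math. 152 (2000).

\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, The behaviour of eigenstates of
arithmetic hyperbolic manifolds, Comm. Math. Phys. 161 (1994).

\bibitem[ST]{ST} K. Soundararajan and J. Thorner, Weak subconvexity without a
Ramanujan hypothesis, Duke Math. J. 168 (2019).

\bibitem[TZ]{TZ} J. Thorner and A. Zaman, An unconditional $GL_n$ large sieve,
Adv. Math. 378 (2021).

\bibitem[W]{W} T. Watson, Rankin triple products and quantum chaos, Ph.D.
thesis, Princeton University, 2002.

\bibitem[Z]{Z} S. Zelditch, Uniform distribution of eigenfunctions on compact
hyperbolic surfaces, Duke Math. J. 55 (1987).

\end{thebibliography}

\end{document}
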